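\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\oM}{\overline{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Purity for Calabi-Yau families]{Purity for Calabi-Yau families
and toroidal compactifications of their moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

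\begin{abstract}
We prove a purity theorem for families of polarized Calabi-Yau varieties
of any dimension. It implies that a smooth family on the complement of a
normal crossing divisor extends, after taking roots of the divisor, to a
family with semi-log-canonical Calabi-Yau fibers. No blow-up of the base
is needed. In particular, \emph{every} toroidal compactification of the
moduli of polarized abelian varieties, K3 surfaces or hyperK\"ahler
manifolds underlies a smooth stack over which the universal family extends.

In the other direction, the normalization of every weak K-moduli
compactification of these spaces lies between a toroidal and the
Baily-Borel compactification. Hence it is log canonical and log minimal.
For K3 surfaces and hyperK\"ahler manifolds, this proves Odaka's
conjecture that it is semitoric.
\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces of polarized Calabi-Yau varieties have compactifications of
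two kinds. Some are chosen for their geometry, such as normal crossing
compactifications and the toroidal compactifications of \cite{AMRT}. Others
carry a family of semi-log-canonical (slc) Calabi-Yau degenerations. Odaka
\cite{Od20, Od21} calls the latter \emph{very weak K-moduli}, and
\emph{weak K-moduli} when the family is effective. How the two kinds
compare is an old problem.

Families have so far been obtained by letting the degenerations choose the
base. Weak semistable reduction \cite{AK} and the minimal model program
(MMP) give a family over some unspecified compactification
\cite[\S 1.2]{Od20}. Alexeev \cite{Ale} showed that stable pairs select the
second Voronoi compactification of $A_g$. Alexeev and Engel \cite{AE}
showed that a recognizable divisor selects a semitoric compactification of
the moduli of K3 surfaces. We show that the base can be prescribed.

\begin{Thm}[Purity - see Theorems \ref{purity} and \ref{root}]\label{intro1}
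Let $S$ be smooth and $\Delta\subset S$ a normal crossing divisor. Every
family of polarized Calabi-Yau manifolds over $S\setminus\Delta$ extends to
a family of polarized slc Calabi-Yau varieties over a root stack of
$(S,\Delta)$. Every such extension given outside a subset of codimension
two extends uniquely across that subset.
\end{Thm}

For stable curves, this is the theorem of Moret-Bailly and de Jong-Oort
\cite{MB, dJO}. We also give a necessary and sufficient condition for
extension across codimension two, with no assumption on the discriminant.

\begin{Thm}[Universal families - see Corollary \ref{toroidal}]\label{intro2}
Every toroidal compactification of the moduli space of polarized abelian
varieties, K3 surfaces or hyperK\"ahler manifolds is the good moduli space
of a smooth stack, with normal crossing boundary, over which the universal
family extends with polarized slc Calabi-Yau fibers. The stack is
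Deligne-Mumford if the fan is simplicial.
\end{Thm}

The fan is not refined, and no level structure is added. We do not claim
that these families are effective along the boundary. Our last theorem
describes what effectivity forces on a compactification.

\begin{Thm}[Log minimality - see Theorem \ref{sandwich}]\label{intro3}
For the same moduli spaces, the normalization $\oM^\nu$ of any weak
K-moduli compactification admits birational morphisms
$\oM^{\Sigma}\to\oM^\nu\to\oM^{\rm BB}$ from a toroidal compactification
and to the Baily-Borel compactification. With its natural boundary, it is
log canonical and its log canonical divisor is semiample.
\end{Thm}

Odaka proved log minimality in \cite[Theorem 3.2]{Od21}, for surfaces and
hyperK\"ahler manifolds, assuming that the compactification is log
canonical and that the boundary fibers have locally trivial normal crossing
models. He deduced semitoricity under similar hypotheses
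\cite[Corollary 3.2]{Od22}, and conjectured it in general, allowing Artin
stacks \cite[Conjecture 4.1]{Od22}. Theorem \ref{intro3} needs neither
hypothesis and allows Artin stacks. For domains of type IV, its conclusion
characterizes semitoric compactifications \cite[\S 5]{AE}. So the conjecture
holds for K3 surfaces and for all hyperK\"ahler manifolds. We also prove a
version of the toroidal domination for arbitrary Calabi-Yau manifolds.

The closest predecessors of Theorem \ref{intro1} are the S-completeness
theorem of \cite{ABB} and the multi-degenerations of Blum and Liu
\cite{BL}. They extend torus-equivariant families that are glued from
models of a single one-parameter degeneration. Like them, we use the MMP
together with Koll\'ar's criterion for local stability. For abelian
varieties, there are also the extension theorem for semi-abelian schemes
\cite[V.6.7]{FC} and multi-parameter Mumford constructions (see
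\cite{EGS}). For Theorem \ref{intro3}, the idea of controlling the limits
along each toroidal boundary divisor comes from \cite{AE} and
\cite[\S 2]{Od22}. There it rests on the explicit deformation theory of
Kulikov surfaces \cite{FS}. We replace that theory by an equisingularity
statement for dlt models in any dimension, Proposition \ref{equi}. The
common tool in our proofs is the total volume of the fibers. Its order of
growth bounds discrepancies, and the continuity of its leading coefficient
prevents new log canonical centers from appearing.

After the preparation in \S\ref{prep}, we construct the families in
\S\ref{pur.sec} and study weak K-moduli in \S\ref{min.sec}. The appendix
contains two lemmas on normal crossing pairs. We work over $\C$.

\section{Preparation - Setup and volume functions}\label{prep}

\subsection{Families and moduli}

We follow \cite{Kol13, Kol23} for singularities and locally stable families.

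\begin{Def}
A \emph{Calabi-Yau family} over a reduced base $S$ consists of a flat
projective morphism $f\colon X\to S$ with connected slc fibers of dimension
$n$, and an $f$-ample $\Q$-line bundle $L$. We require
$\omega_{X/S}^{[r]}$ to be trivial locally on $S$ for some $r>0$. The
\emph{Hodge bundle} is the $\Q$-line bundle
$\lambda=\frac1r f_*\omega^{[r]}_{X/S}$. A \emph{generator} is a nowhere
vanishing section $\eta$ of $\omega_{X/S}^{[r]}$. We replace $\eta$ by its
powers freely, and take $r$ even.
\end{Def}

Fix an integral Deligne-Mumford moduli stack $\M^o$ of smooth polarized
Calabi-Yau varieties, with its universal family. The following includes the
weak K-moduli of \cite{Od21} and the Artin version of \cite[\S 4]{Od22}.

\begin{Def}\label{weakK}
A \emph{weak K-moduli stack} is an integral algebraic stack
$\overline{\M}$ of finite type, containing $\M^o$ as an open substack, with
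a Calabi-Yau family extending the universal one, such that:
\begin{enumerate}
\item it has a proper good moduli space $\oM$ \cite{Alp}, birational to
the coarse space of $\M^o$;
\item (effectivity) each polarized variety occurs as the fiber over at
most countably many $\C$-points.
\end{enumerate}
\end{Def}

\begin{Def}\label{locsym}
We say that $\M^o$ is \emph{of locally symmetric type} if it is open in a
stack $\M$ with the following properties.
\begin{enumerate}
\item $\M$ is a gerbe with finite inertia over $[\Gamma\backslash\DD]$, for
a Hermitian symmetric domain $\DD$ and an arithmetic group $\Gamma$ acting
effectively.
\item The universal family extends over $\M$ with klt fibers.
\item $\lambda$ with its $L^2$ metric is a positive rational multiple of
the canonical bundle of $\M$ with its invariant metric.
\end{enumerate}
We then put $M=\Gamma\backslash\DD$.
\end{Def}

\begin{Ex}
Polarized abelian varieties are of this type. So are polarized K3 surfaces,
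where the fibers over $\M$ have ADE singularities \cite[\S 2]{AE}. For
polarized hyperK\"ahler manifolds, the K-moduli space is
$\Gamma\backslash\DD$ up to normalization \cite[Theorem 8.3]{OO}. Take for
$\M$ the normalized main component of the fiber product of the K-moduli
stack and $[\Gamma\backslash\DD]$ over the K-moduli space. Ample models of
Kuranishi families give local sections over $\DD$. A normal separated
Deligne-Mumford stack with local sections over its coarse space is a gerbe,
which gives (1). The Fujiki relation gives (3).
\end{Ex}

\subsection{Results from birational geometry}

Besides \cite{BCHM} and the existence of dlt modifications, we use the
following.

\begin{enumerate}[(F1)]
\item (\cite[4.54--4.56]{Kol23}; cf.\ \cite[Proposition 2.1]{BL}.) Let
$f\colon X\to S$ be dominant, with $X$ normal and $S$ smooth, and let
$B\ge0$. Let $H$ be the sum of the coordinate hyperplanes at $s\in S$. Then
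$(X,B)\to S$ is locally stable near $X_s$ if and only if $(X,B+f^*H)$ is lc
near $X_s$.
\item (\cite[Theorem 1.8]{Bir}.) Let $(W,B)$ be $\Q$-factorial klt, let
$W\to S$ be a projective contraction, and let $K_W+B\sim_\Q F\ge0$. Suppose
that $F$ is vertical, and that every prime divisor of $S$ is the image of a
prime divisor not contained in $F$. Then a $(K_W+B)$-MMP over $S$
terminates and contracts exactly the components of $F$.
\item (\cite[Theorem 4.40]{Kol13}.) Let $(Y,D)$ be dlt and projective over
a curve $C$, with connected fibers and $K_Y+D\sim_{\Q,C}0$. Suppose that
all lc centers lie over $0\in C$. Then all minimal lc centers have the same
dimension.
\item (\cite[Proposition 34]{dFKX}.) Suppose that an lc center of
codimension $c$ of an lc pair lies on $c$ reduced $\Q$-Cartier divisors
whose sum is at most the boundary. Then, at its generic point, the pair is
the quotient of a simple normal crossing (snc) pair by a finite abelian
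group preserving each component.
\end{enumerate}

\subsection{Volume functions}

For a generator $\eta$ and a klt fiber $X_s$, put
\[
v_\eta(s)=\int_{X_s}|\eta|^{2/r}<\infty .
\]
An \emph{arc} is a morphism $\gamma$ from a smooth pointed curve $(C,0)$,
with local parameter $u$, such that the family is defined and has klt
fibers over $\gamma(C\setminus 0)$. We shrink $C$ freely.

We recall the asymptotic formula of Boucksom and Jonsson
\cite[Theorem A and \S 8]{BJ}. Let $W\to C$ be projective, let $\rho$ be a
rational relative $r$-canonical form, and put
$B=-\frac1r\dv(\rho\otimes(du/u)^r)$. Suppose that $(W,B)$ is dlt and that
$\lfloor B\rfloor$ is nonempty and lies over $0$. Let $e+1$ be the largest
codimension of a stratum of $\lfloor B\rfloor$. Then, as $u\to0$,
\begin{equation}\label{mass}
\int_{W_u}|\rho|^{2/r}\sim
\frac{(2\pi)^e}{e!}\Bigl(\sum_Z\frac1{b_Z}\int_Z|\rho_Z|^{2/r}\Bigr)
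(-\log|u|)^e .
\end{equation}
Here $Z$ runs over the strata of codimension $e+1$, and $\rho_Z$ is the
residue of $\rho\otimes(du/u)^r$. The number $b_Z$ is the product of the
multiplicities in $W_0$ of the components containing $Z$. Each summand is
finite and positive.

If a Calabi-Yau family and its generator $\eta$ are defined over all of
$C$, then \eqref{mass} applies to a dlt modification of $(X,X_0)$. Hence
\begin{equation}\label{loggrowth}
(-\log|u|)^{-N}\le v_\eta(u)\le(-\log|u|)^N
\end{equation}
near $0$, for some $N$. Note that $v_{g\eta}=|g|^{2/r}v_\eta$. So two
generators over $C\setminus0$ which both satisfy \eqref{loggrowth} differ
by a function invertible at $0$.

\begin{Def}
Let $S$ be smooth and consider a Calabi-Yau family, with klt generic fiber,
over a dense open subset $S^o$.

A generator $\eta$ is \emph{tempered on $S$} if
$v_\eta(\gamma(u))=O(|u|^{-\epsilon})$ for all arcs $\gamma$ in $S$ and all
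$\epsilon>0$.

Suppose that $\Delta=S\setminus S^o$ is a normal crossing divisor and that
all fibers are klt. The family is \emph{admissible} if $\lambda$ extends to
a $\Q$-line bundle $\bar\lambda$ on $S$ whose local generators $\eta$
behave as follows. Near a point where $\Delta=\{t_1\cdots t_j=0\}$ with
$j\ge1$, put $\ell=-\log|t_1\cdots t_j|$. Then
\begin{enumerate}
\item $\ell^{-N}\le v_\eta\le\ell^N$ for some $N$;
\item if $j=1$, then $v_\eta/\ell^d$ extends to a positive continuous
function for some $d\ge0$.
\end{enumerate}
\end{Def}

Generators of $\bar\lambda$ are tempered. Admissibility is preserved by
smooth base change and by Kummer covers along $\Delta$.

\begin{Lem}\label{hodge}
A Calabi-Yau family over the complement of a normal crossing divisor is
admissible if its fibers are smooth, or if it is pulled back from a stack
$\M$ as in Definition \ref{locsym}.
\end{Lem}

\begin{proof}
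Locally on $S$, there is a polarized integral variation of Hodge structure
on $S^o$ with a complex direct factor $\mathbb V$ such that the last
nonzero Hodge subbundle $F$ of $\mathbb V$ has rank one, and $\lambda$ is
isometric to a positive rational multiple of $F$. For smooth fibers, take
the eigenspace containing $\eta^{1/r}$ in the primitive middle cohomology
of the \'etale cyclic cover defined by a generator $\eta$. In the second
case, take the $(\dim\DD)$-th exterior power of the adjoint variation.

Define $\bar\lambda$ by the canonical extension of $F$ on a Kummer cover
with unipotent monodromy. Then (1) is the standard norm estimate
\cite{Sch, CKS}. Let $j=1$. By the nilpotent orbit theorem, the squared
norm of a generator of this extension is a polynomial in $\ell$, with
coefficients continuous on $\Delta$, up to a term tending uniformly to $0$.
At each point of $\Delta$, the limit of $F$ lies in a single piece
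$I^{p,q}$ of the limit mixed Hodge structure, since it has rank one. The
degree of the polynomial is determined by $(p,q)$, and its leading
coefficient is positive, because the limit is polarized
\cite[Theorems 6.6, 6.16]{Sch}. As $(p,q)$ is locally constant on $\Delta$,
we get (2).
\end{proof}

\section{Purity and universal families}\label{pur.sec}

\subsection{Statements}

\begin{Thm}[Purity]\label{purity}
Let $S$ be a smooth variety and $U\subset S$ an open subset whose
complement has codimension at least two. Consider a Calabi-Yau family over
$U$ with klt generic fiber, and extend its Hodge bundle to a $\Q$-line
bundle $\lambda$ on $S$.
\begin{enumerate}
\item The family extends to a Calabi-Yau family over $S$ if and only if the
local generators of $\lambda$ on $S$ are tempered. The extension is unique.
\item This condition holds if there is a normal crossing divisor
$\Delta\supset S\setminus U$ such that the family over $S\setminus\Delta$
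is admissible, for instance smooth.
\end{enumerate}
\end{Thm}

For a normal crossing divisor $\Delta$ on a smooth stack $\cS$, let $\cS_m$
be the stack obtained by taking the $m$-th root of every local branch of
$\Delta$ \cite{MO}.

\begin{Thm}[Extension without blow-ups]\label{root}
Let $\cS$ be a smooth algebraic stack of finite type and $\Delta$ a normal
crossing divisor. Every admissible family over $\cS\setminus\Delta$ extends
to a Calabi-Yau family over $\cS_m$, for all sufficiently divisible $m$.
\end{Thm}

\begin{Cor}\label{toroidal}
Let $\M^o$ be of locally symmetric type and let $\oM^\Sigma$ be any
toroidal compactification of $M$. Then $\M$ is the complement of a normal
crossing divisor in a smooth algebraic stack, with good moduli space
$\oM^\Sigma$, over which the universal family extends to a Calabi-Yau
family. If $\Sigma$ is simplicial, this stack is proper and
Deligne-Mumford.
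\end{Cor}

\begin{Rem}
The condition in Theorem \ref{purity} (1) can fail. It fails for the
pullback along $\A^2\setminus0\to\mathbb P^1$ of any Calabi-Yau family with
$\deg\lambda>0$.

It also matters that the polarization is a line bundle rather than a
divisor. By Theorem \ref{root}, the universal Prym variety extends over a
root stack of the whole stack of admissible double covers. In contrast, the
Prym map to the second Voronoi compactification is in general not a
morphism \cite{FSm}.
\end{Rem}

\subsection{Construction by the MMP}\label{constr}

Let $S$ be a smooth affine variety with a nowhere vanishing top form
$\theta$. Let $(X^o,L^o)\to S^o$ be a Calabi-Yau family with klt generic
fiber over a dense open subset, and let $\eta$ be a generator which is
tempered on $S$. Note that $X^o$ is normal. By a \emph{divisor over $S$} we
mean a prime divisor on a normal $S$-variety birational to $X^o$ over $S$.
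For such a divisor $E$, put
\[
a(E)=1+\tfrac1r\ord_E(\eta\otimes\theta^r).
\]

\begin{Lem}\label{discrep}
We have $a(E)>0$, and $a(E)\ge\ord_E(H)$ for every reduced snc divisor $H$
on $S$.
\end{Lem}

\begin{proof}
If $E$ dominates $S$, then $a(E)$ is a log discrepancy of the klt generic
fiber and $\ord_E(H)=0$. Otherwise $\ord_E$ restricts on $\C(S)$ to
$b\cdot\ord_P$, where $b\ge1$ and $P$ is a prime divisor on a smooth
birational model $S'\to S$. Let $\alpha$ be the log discrepancy of $P$ over
$S$. Since $\alpha\ge1$ and $\alpha\ge\ord_P(H)$, it suffices to show
$a(E)\ge b\alpha$.

Realize $E$ on a smooth model $W\to S'$. Take a general curve $C\subset S'$
meeting $P$ transversally at $0$. Then $W_C$ is smooth and generically
transversal to $E$. The form $\theta$ vanishes to order $\alpha-1$ along
$P$. So, by adjunction, $\eta\otimes du^r$ has order
$r(a(E)-1-b(\alpha-1))$ along $E\cap W_C$. If $z$ is a local equation of
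$E\cap W_C$ at a general point, the measure
$|u|^{2\epsilon-2}|\eta\otimes du^r|^{2/r}$ has density comparable to
\[
|z|^{2(a(E)-b\alpha+b\epsilon)-2}.
\]
By Fubini's theorem, its total mass over a small disc is
$\int v_\eta|u|^{2\epsilon-2}|du|^2$. This is finite for each $\epsilon>0$,
since $\eta$ is tempered. Thus $a(E)-b\alpha+b\epsilon>0$ for each
$\epsilon>0$.
\end{proof}

\begin{Prop}\label{build}
Let $\E$ be a finite set of divisors over $S$ with $a(E)=1$ for all
$E\in\E$. Suppose that their centers on $S$ are exactly the divisorial
components of $S\setminus S^o$. Regard $L^o$ as a $\Q$-divisor and fix
$c_E\in\Q$ for $E\in\E$. For divisible $l$, let $R_l$ consist of the
rational functions $\phi$ such that
\[
\dv\phi+lL^o\ge0\ \text{ on }X^o,\qquad
\ord_E\phi+lc_E\ge0\ \text{ for all }E\in\E .
\]
Then $R=\bigoplus R_l$ is a finitely generated $\mathcal O(S)$-algebra, and
$\Proj R\to S$ is a Calabi-Yau family extending $(X^o,L^o)$.
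\end{Prop}

\begin{proof}
Choose a normal variety $\overline X$, projective over $S$, which restricts
to $X^o$. Take a log resolution $W\to\overline X$ of the preimage of
$S\setminus S^o$ on which all members of $\E$ appear. Call a prime divisor
of $W$ \emph{retained} if it is a divisor of $X^o$ or belongs to $\E$.
Retained divisors have $a=1$. Let $F_1,\dots,F_p$ be the other prime
divisors. By Lemma \ref{discrep} we can choose a rational
$\epsilon\in(0,1)$ smaller than all $a(F_i)$. Then
$B=(1-\epsilon)\sum F_i$ is a klt boundary, and
\[
K_W+B\sim_\Q F:=\sum(a(F_i)-\epsilon)F_i ,
\]
where all coefficients are positive.

First run a $(K_W+B)$-MMP over $\overline X$. It contracts only components
of $F$. By the negativity lemma, it contracts all those meeting the
preimage of $X^o$. What remains of $F$ lies over $S\setminus S^o$, and
every prime divisor of $S$ is the image of a retained divisor. So (F2)
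applies. We obtain a $\Q$-factorial klt variety $Y$, projective over $S$,
whose prime divisors are exactly the retained ones. In particular
$K_Y\sim_\Q0$.

Let $A$ be the sum of the closure of $L^o$ and $\sum c_EE$. It is big over
$S$, and $R$ is its section ring. Write $A\sim_\Q A'\ge0$. For small
$\delta>0$ the pair $(Y,\delta A')$ is klt, so $R$ is finitely generated
\cite{BCHM}. Moreover $Y\dashrightarrow X:=\Proj R$ is a birational
contraction, and $X$ restricts to $X^o$ over $S^o$.

Every prime divisor of $X$ is retained. Hence $\eta\otimes\theta^r$
trivializes $\omega_X^{[r]}$, and $a(\cdot)$ is the log discrepancy
function of $X$. By Lemma \ref{discrep}, applied locally on $S$, the pair
$(X,f^*H)$ is lc for every reduced snc divisor $H$. By (F1), $X\to S$ is
flat with slc fibers. The fibers are connected because $S$ is normal and
the generic fiber is geometrically connected.
\end{proof}

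\subsection{Proofs of the statements}

\begin{proof}[Proof of Theorem \ref{purity}]
Suppose that an extension $X$ exists. Then the generators are tempered by
\eqref{loggrowth}. Also $X$ is normal and $X\setminus X_U$ has codimension
at least two. Hence $X=\Proj\bigoplus\iota_*f_*L^{l}$, where
$\iota\colon U\to S$ is the inclusion and $l$ is divisible. This proves
uniqueness, and shows that existence is local on $S$. Locally, existence is
Proposition \ref{build} with $S^o=U$ and $\E=\emptyset$.

For (2), let $\eta$ and $\bar\eta$ be local generators of $\lambda$ and
$\bar\lambda$. Both satisfy \eqref{loggrowth} along a general arc
transversal to a component of $\Delta$, since this arc lies in $U$. So
$\eta/\bar\eta$ has neither zeros nor poles. Thus $\lambda=\bar\lambda$,
and $\eta$ is tempered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{root}]
We may assume that $L$ is relatively very ample. Extend $f_*L$ to a
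coherent sheaf on $\cS$, and take the closure of the family in its
projectivization. Functorial resolution gives a smooth stack $W$, projective
over $\cS$, on which the exceptional locus and the preimage of $\Delta$
form a normal crossing divisor. Let $L_W$ be the pullback of
$\mathcal O(1)$.

Work on a smooth affine chart $S$ with $\Delta=\{t_1\cdots t_j=0\}$, a
nowhere vanishing top form $\theta$, and a generator $\eta$ of
$\bar\lambda$. For a prime divisor $E$ of $W_S$ mapping onto a component of
$\Delta$, put $b_E=\ord_E(\Delta)$. Then $a(E)\ge b_E$ by Lemma
\ref{discrep}. Call $E$ \emph{essential} if $a(E)=b_E$. This condition does
not depend on $\theta$ and $\eta$, and is preserved by smooth base change.
So it defines a set of divisors on $W$.

There is an essential divisor over each component of $\Delta$. Suppose
there is none over a component of $\{t_1=0\}$. Then, for small
$\epsilon>0$, the measure
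$|t_1|^{-2-2\epsilon}|\eta\otimes\theta^r|^{2/r}$ has finite mass on $W_S$
over a neighborhood of a general point of that component. By Fubini's
theorem, $v_\eta|t_1|^{-2-2\epsilon}$ is integrable there. This contradicts
$v_\eta\ge\ell^{-N}$.

Let $m$ be a multiple of all the $b_E$, and let $W_m$ be the normalization
of $W\times_\cS\cS_m$. A chart of $\cS_m$ is the cover $S_m\to S$ given by
$t_i=\tau_i^m$. Let $E'$ be a divisor above an essential divisor $E$. By
Abhyankar's lemma, $\ord_{E'}(\tau_1\cdots\tau_j)=1$. The form
$\eta\otimes(\theta/t_1\cdots t_j)^r$ has a pole of order exactly $r$ along
$E$, hence also along $E'$. Since $\theta/t_1\cdots t_j$ pulls back to a
generator of the logarithmic top forms on $S_m$, we get $a(E')=1$, computed
over $S_m$.

Remove from $W_m$ the components of the preimage of $\Delta$ which do not
lie above essential divisors. Let $g\colon W'\to\cS_m$ be the result, and
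put $R=\bigoplus_l g_*L_W^{l}$. This algebra commutes with smooth base
change. On the chart $S_m$, it is an algebra as in Proposition \ref{build},
with $\E$ the set of the divisors $E'$. Hence $\Proj R\to\cS_m$ is the
required family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toroidal}]
Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index, with
quotient $G$. Let $S$ be the toroidal compactification of
$\Gamma'\backslash\DD$ given by $\Sigma$. It is a toroidal embedding, and
$S/G=\oM^\Sigma$.

By Satriano's theorem \cite{Sat}, $S$ is the good moduli space of a
canonical smooth stack $\mathfrak S$ with normal crossing boundary,
isomorphic to $S$ over the interior. \'Etale locally, it is the Cox quotient
presentation of an affine toric variety. In particular it is
Deligne-Mumford and proper over $S$ when $\Sigma$ is simplicial. Being
canonical, it carries an action of $G$, and the interior of
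$[\mathfrak S/G]$ is $[\Gamma\backslash\DD]$.

By Lemma \ref{gerbe}, $\M$ extends to a gerbe $\cS$ with finite inertia
over a root stack of $[\mathfrak S/G]$. Apply Lemma \ref{hodge} and Theorem
\ref{root} to $\cS$. Taking roots and finite gerbes preserves the good
moduli space, as well as being proper and Deligne-Mumford.
\end{proof}

\section{Log minimality of weak K-moduli}\label{min.sec}

\subsection{Statements}

\begin{Thm}\label{sandwich}
Let $\overline\M$ be a weak K-moduli stack for $\M^o$, with good moduli
space $\oM$.
\begin{enumerate}
\item Let $(S,\Delta)$ be an snc pair and $S\setminus\Delta\to\M^o$ a
morphism. Then $S\dashrightarrow\oM$ becomes a morphism after finitely many
blow-ups of strata.
\item Suppose that $\M^o$ is of locally symmetric type. Then, for some fan
$\Sigma$, the natural map to the Baily-Borel compactification factors as
\[
\oM^\Sigma\to\oM^\nu\to\oM^{\rm BB}.
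\]
Let $\Delta$ be the divisorial part of $\oM^\nu\setminus M$. Let
$B=\sum(1-1/m_i)B_i$, where the $B_i$ are the closures of the branch
divisors of $\DD\to M$ and the $m_i$ are the ramification indices. Then
$(\oM^\nu,B+\Delta)$ is lc, and $K_{\oM^\nu}+B+\Delta$ is the pullback of
an ample $\Q$-line bundle on $\oM^{\rm BB}$.
\end{enumerate}
\end{Thm}

A normal compactification of an arithmetic quotient of type IV is semitoric
exactly when it lies between a toroidal and the Baily-Borel
compactification \cite[\S 5]{AE}. So we obtain:

\begin{Cor}
The normalization of every weak K-moduli compactification of polarized K3
surfaces or hyperK\"ahler manifolds is semitoric.
\end{Cor}

We reduce Theorem \ref{sandwich} to a local statement. Consider a family
over $S\setminus\Delta$ and a point $s\in S$. Take an arc with
$\gamma(0)=s$ and smooth fibers over $C\setminus0$, and any extension of the
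pulled back family to a Calabi-Yau family over $C$. We call its polarized
central fiber a \emph{limit at $s$}.

\begin{Thm}\label{countable}
Let $S$ be smooth and $\Delta$ a smooth divisor. An admissible family over
$S\setminus\Delta$ with smooth generic fiber has at most countably many
limits at each $s\in\Delta$, up to isomorphism.
\end{Thm}

\subsection{Equisingularity of dlt models}\label{equi.sec}

\subsubsection{Notation and Assumptions}

\begin{itemize}
\item $S$ is smooth and affine of dimension $k$, the divisor
$\Delta=\{t=0\}$ is smooth and irreducible, $s\in\Delta$, and
$\theta=dt\wedge\theta_0$ is a nowhere vanishing top form.
\item $(X,L)\to S$ is a Calabi-Yau family with generator $\eta$. Its
generic fiber is smooth, and it is admissible over $S\setminus\Delta$. By
the proof of Theorem \ref{purity} (2), $\eta$ generates $\bar\lambda$. We
write $c\colon\Delta\to\mathbb R_{>0}$ for the continuous boundary value of
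$v_\eta/\ell^d$.
\item An \emph{lc place} is a divisor $E$ over $S$ with $a(E)=\ord_E(t)$.
Its center on $S$ is $\Delta$. Otherwise the center would lie generically
in a smooth divisor transversal to $\Delta$, against Lemma \ref{discrep}.
Lc places are monomial on a fixed log resolution, so there are countably
many.
\item A \emph{model} is a normal variety $Y$, projective over $S$, with a
small birational morphism to $X$ over $S\setminus\Delta$, such that all
components of the reduced preimage $D_Y$ of $\Delta$ are lc places. Then
$\dv(\eta\otimes(\theta/t)^r)=-rD_Y$. By Lemma \ref{discrep},
$(Y,D_Y+H)$ is lc whenever $\Delta+H$ is a reduced snc divisor on $S$. We
omit pullbacks from the notation.
\item A \emph{transversal arc} is an arc with $\gamma(0)=s$ and
$u=t\circ\gamma$, whose fibers over $C\setminus0$ are smooth.
\end{itemize}

\begin{Prop}\label{equi}
Let $Y$ be a $\Q$-factorial model such that $(Y,D)$ is dlt, where $D=D_Y$.
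Let $C$ be a transversal arc.
\begin{enumerate}
\item $Y_C$ is normal, $D_C:=D|_{Y_C}$ is the reduced fiber over $s$, and
$(Y_C,D_C)$ is dlt and crepant birational to $(X_C,X_s)$.
\item Let $Y^*$ be the open set where $(Y,D)$ is snc with all strata smooth
over $\Delta$. Then $Y^*$ contains the generic point of every stratum of
$D_C$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Step 1: the restriction to $C$.}
After the \'etale base change $S\times_{\A^1}C\to S$, we may assume that
$C=\{z_2=\dots=z_k=0\}$, where $t,z_2,\dots,z_k$ are coordinates at $s$.
The components of $D$ are normal, so they remain $\Q$-Cartier. Put
$H=\{z_2\cdots z_k=0\}$.

Apply (F1) to $(z_2,\dots,z_k)\colon Y\to\A^{k-1}$. It shows that
$(Y_C,D_C)$ is an slc pair of pure dimension $n+1$. In particular $Y_C$,
and hence $Y$, is regular at the generic points of the support $Y_s$ of
$D_C$. So $D_C$ is reduced. Over $C\setminus0$ we have $Y_C=X_C$, since a
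small morphism onto a smooth variety is an isomorphism. Thus $Y_C$ is
normal. By adjunction, $\dv(\eta\otimes(du/u)^r)=-rD_C$. This gives the
crepancy.

\emph{Step 2: the strata of $D$.}
Let $T$ be a stratum of $D$, and write $(K_Y+D)|_T=K_T+B_T$. By adjunction
$(T,B_T+H)$ is lc. So $(T,B_T)\to\Delta$ is locally stable near $s$, by
(F1).

We claim that every generic point $\zeta$ of $T_s$ lies in $Y^*$. It is an
lc center of $(Y,D+H)$, being a component of an intersection of lc centers.
The components of $D$ containing $T$ and the divisors $\{z_i=0\}$ show that
(F4) applies. So the pair at $\zeta$ is \'etale locally a diagonal quotient
of an snc pair, by a group which we may take without pseudo-reflections.
Each $\{z_i=0\}$ is reduced and Cartier, so the group acts trivially on the
corresponding coordinate. It therefore fixes the preimage of $T$ pointwise.
As $Y$ is smooth at the generic point of $T$, the group is trivial. Thus
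$(Y,D+H)$ is snc at $\zeta$, which proves the claim.

\emph{Step 3: the value $c(s)$.}
The restriction of $(Y,D)$ to a general curve through a general point
$x\in\Delta$ is dlt, and its strata are the components of the $T_x$. By
\eqref{mass}, the largest codimension of a stratum of $D$ is $d+1$, and
\begin{equation}\label{coefficient}
c(x)=\frac{(2\pi)^d}{d!}\sum_{\operatorname{codim}T=d+1}
\frac{\mu_T(x)}{b_T},
\qquad \mu_T(x)=\int_{T_x}|\rho_T|^{2/r}.
\end{equation}
Here $\rho_T$ is the residue of $\eta\otimes(\theta/t)^r$ along $T$,
divided by $\theta_0^r$. It generates $r(K_{T/\Delta}+B_T)$.

We claim that \eqref{coefficient} also holds at $x=s$. We may assume
$k\ge2$. Take a smooth curve $C'\subset\Delta$ through $s$ whose other
points are general, and let $T$ have codimension $d+1$. Then
$(T,B_T)|_{C'}$ is locally stable, and its general fibers are klt because
$T$ is a minimal stratum. Apply \eqref{mass} to a dlt modification of
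$(T_{C'},B_T|_{T_{C'}}+T_s)$, whose reduced boundary is the whole reduced
central fiber. By \eqref{coefficient} and the continuity of $c$, the
function $\mu_T$ is bounded on $C'\setminus s$ near $s$. Hence $e=0$, that
is, the components of this central fiber are disjoint. The modification has
connected fibers, so it has no exceptional divisors. Since $T_s$ is reduced,
\eqref{mass} now says that $\mu_T(x)\to\mu_T(s)$ along $C'$. The claim
follows from the continuity of $c$.

\emph{Step 4: there are no other lc centers.}
Take a dlt modification $(Y'_C,D'_C)\to(Y_C,D_C)$ which is an isomorphism
over $Y^*\cap Y_C$. Along $C$ we have $v_\eta\sim c(s)\ell^d$. So, by
\eqref{mass}, the largest codimension of a stratum of $D'_C$ is $d+1$, and
$c(s)$ is a sum of positive contributions from these strata. By Step 2, they
include the components of $T_s$ for all $T$ of codimension $d+1$. By Step
3, these components already contribute $c(s)$. Hence there are no others.

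By (F3), every stratum of $D'_C$ contains one of codimension $d+1$, and so
meets $Y^*$. Every lc center of $(Y_C,D_C)$ is the image of such a stratum.
This proves (2), and shows that $(Y_C,D_C)$ is dlt.
\end{proof}

\begin{Cor}\label{irred}
After replacing $S$ by an \'etale neighborhood of $s$, the following holds.
For every $\Q$-factorial model $Y$ and every component $V$ of $D_Y$, the
fiber $V_s$ is irreducible of dimension $n$.
\end{Cor}

\begin{proof}
Fix one dlt model. By splitting Stein factorizations over an \'etale
neighborhood, we may assume that each of its strata has connected fiber
over $s$. Every lc place $V$ is monomial along such a stratum $T$, so
$\C(V)$ is purely transcendental over $\C(T)$. Hence $T$ and the
normalization of $V$ have the same Stein factorization over $\Delta$. So
$V_s$ is connected, on any model containing $V$.

Suppose that $(Y,D_Y)$ is dlt, and choose a transversal arc. Since $V$ is
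$\Q$-Cartier, $V_s$ is a union of components of $D_C$. If two of them met,
$V\to\Delta$ would not be smooth along a stratum of $D_C$, against
Proposition \ref{equi}. So $V_s$ is irreducible of dimension $n$.

In general, apply this to a $\Q$-factorial dlt modification of $(Y,D_Y)$,
which is again a model. Then $V_s$ is the image of an irreducible variety
of dimension $n$, and $\dim V_s\ge n$ by semicontinuity.
\end{proof}

\subsection{Limits along arcs}

\begin{proof}[Proof of Theorem \ref{countable}]
A ramified base change of $C$ does not change a limit. So we need only
consider arcs with $t\circ\gamma=u^m$, where $m$ is sufficiently divisible.
They lift to transversal arcs on $S[t^{1/m}]$, where the family extends by
Theorem \ref{root}. There are countably many $m$. Thus it suffices to treat
transversal arcs in the setting of \S\ref{equi.sec}, and we may assume the
conclusion of Corollary \ref{irred}.

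Let $Y\to X$ be a $\Q$-factorial dlt modification of $(X,X_\Delta)$, with
$D_Y=\sum V_i$. Put $A=L+\sum c_iV_i$ with $c_i\in\Q$. For small $\delta>0$,
the pair $(Y,D_Y-\delta\dv t)$ is klt with trivial log canonical class, and
$A$ is big over $S$. By \cite{BCHM}, an $A$-MMP over $S$ terminates and
leads to the ample model $(\tilde X,\tilde A)$:
\[
Y=Y^0\dashrightarrow Y^1\dashrightarrow\cdots\dashrightarrow Y^N\to\tilde X .
\]
The section ring of $A$ depends only on the lc places $V_i$ and the numbers
$c_i$. So there are countably many such $(\tilde X,\tilde A)$. We show that
every limit along a transversal arc is one of their fibers over $s$.

\emph{Step 1: $\tilde X_C$ is the ample model of $A|_{Y_C}$.}
Since $A$ is nef over $S\setminus\Delta$, the MMP changes nothing there. So
each $Y^i$ is a $\Q$-factorial model.

Let $g\colon Y^i\to Z$ be a birational morphism over $S$ onto a normal
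variety, and let $V$ be a component of $D_{Y^i}$ not contracted by $g$. By
Corollary \ref{irred}, $g(V)_s=g(V_s)$ is irreducible, and it has dimension
$n$ by semicontinuity. As $\dim Y^i_s=n$, the morphism $g$ is finite over
the generic point of $g(V)_s$. By Zariski's main theorem, it is an
isomorphism there.

Apply this to the divisorial contractions, to both sides of each flip, and
to $Y^N\to\tilde X$. We find that $\tilde X_s$ has pure dimension $n$, and
that $\tilde X\dashrightarrow Y$ is a local isomorphism at each generic
point of $\tilde X_s$. The variety $\tilde X$ underlies a klt pair, so it is
Cohen-Macaulay, and hence so is $\tilde X_C$. Moreover $\tilde X_C$ agrees
with $Y_C$ over $C\setminus0$ and at the generic points of $\tilde X_s$.
Hence it is normal, and for divisible $l$ we have
\[
H^0(Y_C,lA)\subset H^0(\tilde X_C,l\tilde A).
\]
For large $l$, the right side is generated over $\mathcal O(C)$ by the
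restrictions of the elements of $H^0(\tilde X,l\tilde A)=H^0(Y,lA)$. These
lie in the left side. So equality holds.

\emph{Step 2: the choice of $Y$ and $A$.}
Let $(X',L')\to C$ be a Calabi-Yau family which agrees with $(X_C,L)$ over
$C\setminus0$. By \eqref{loggrowth}, $\eta$ is also a generator for $X'$.
So the components of $X'_0$ are lc places of $(X_C,X_s)$.

Start with any $\Q$-factorial dlt modification $Y_0$ of $(X,X_\Delta)$. By
Proposition \ref{equi}, these lc places are monomial at generic points of
strata which lie in $Y_0^*$. Blow-ups of strata of $Y_0^*$ commute with
restriction to $C$. So a sequence of them makes all components of $X'_0$
appear over $C$. Extend this sequence to a log resolution of $Y_0$, and run
the MMP over $Y_0$ which produces a dlt modification. It changes nothing
over $Y_0^*$, where the resolution is already crepant. Let $Y$ be the
result.

Then $Y_C\dashrightarrow X'$ is a birational contraction. Pull $L'$ back to
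a common resolution and push it down to $Y_C$. The resulting divisor has
ample model $(X',L')$. It differs from $L$ by a divisor supported on $Y_s$,
whose components are the $(V_i)_s$ by Corollary \ref{irred}. So it is
$A|_{Y_C}$ for suitable $c_i$. By Step 1,
$(X',L')\simeq(\tilde X_C,\tilde A)$, and the limit is
$(\tilde X_s,\tilde A)$.
\end{proof}

We need one more lemma, a version of the known extension of period maps
over families with Du Bois fibers.

\begin{Lem}\label{BB}
Let $\M^o$ be of locally symmetric type. Let $S$ be a normal variety with a
Calabi-Yau family which, over a dense open subset, is pulled back from
$\M$. Then $S\dashrightarrow\oM^{\rm BB}$ is a morphism.
\end{Lem}

\begin{proof}
We may assume that there is a generator $\eta$. Take a resolution $S'\to S$
on which the map becomes a morphism $p$. By \cite{BB}, $\lambda$ extends to
an ample $\Q$-line bundle $\lambda^{\rm BB}$ on $\oM^{\rm BB}$. Its local
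generators satisfy \eqref{loggrowth} along arcs \cite[\S 3]{Mum}, and so
does $\eta$. Testing on arcs transversal to the prime divisors of $S'$, we
see that $\eta$ trivializes $p^*\lambda^{\rm BB}$. Hence $p$ contracts the
fibers of $S'\to S$, and factors through $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sandwich}]
We treat two kinds of snc pairs $(S,\Delta)$ together. The first kind are
those in (1). The second are the smooth projective toroidal
compactifications of $\Gamma'\backslash\DD$ with snc boundary, where
$\Gamma'\subset\Gamma$ is neat, normal and of finite index. Both kinds are
preserved by blow-ups of strata.

We claim that $S\dashrightarrow\oM$ is regular at every point $s$ outside
the singular locus of $\Delta$. For the second kind, by Lemma \ref{gerbe},
the map from $S\setminus\Delta$ lifts to $\M$ on a Kummer cover of an
\'etale neighborhood of $s$. So in both cases Lemma \ref{hodge} gives an
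admissible family, on $S$ or on this cover.

Let $G\subset S\times\oM$ be the closure of the graph, and let
$(s,p)\in G$. Take an arc in $G$ through $(s,p)$ whose other points are
general. After a ramified base change, it lifts to the cover just chosen.
The map $\overline\M\to\oM$ is universally closed
\cite[Theorem 4.16]{Alp}. So, after a further base change, the morphism
$C\setminus0\to\M^o$ extends to $C\to\overline\M$. The image of $0$ lies
over $p$, and its fiber is a limit at $s$.

If $s\in\Delta$, there are countably many limits by Theorem
\ref{countable}. If $s\notin\Delta$, the only limit is $X_s$, because $X_s$
is then the only lc place of $(X_C,X_s)$ (cf.\ \cite[\S 2]{Od21}). By
effectivity, $G_s$ is countable, hence finite. The claim follows from
Zariski's main theorem.

By Lemma \ref{criterion}, $S\dashrightarrow\oM$ becomes a morphism after
blow-ups of strata. This proves (1).

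For (2), take the common refinement $\Sigma$ of the
$\Gamma/\Gamma'$-translates of the resulting fan. Passing to the quotient
gives a birational morphism $\oM^\Sigma\to\oM^\nu$. Next, apply Lemma
\ref{BB} to smooth charts of the normalization of $\overline\M$. We get a
morphism from this stack to $\oM^{\rm BB}$. It factors through the good
moduli space, which is $\oM^\nu$ \cite[Theorems 4.16, 6.6]{Alp}.

Finally, $\oM^\Sigma$ with its natural boundary is lc, and its log
canonical divisor is the pullback of an ample $\Q$-line bundle on
$\oM^{\rm BB}$ \cite[Proposition 3.4]{Mum}. Pushing forward gives the same
formula on $\oM^\nu$. So $\oM^\Sigma\to\oM^\nu$ is crepant, and
$(\oM^\nu,B+\Delta)$ is lc.
\end{proof}

\appendix
\section{Two lemmas on normal crossing pairs}

\subsection{Extension of gerbes}

The following form of Abhyankar's lemma takes care of the automorphisms
which act trivially on the period domain.

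\begin{Lem}\label{gerbe}
Let $\cS$ be a smooth algebraic stack of finite type and $\Delta$ a normal
crossing divisor. A gerbe with finite inertia over $\cS\setminus\Delta$
extends to such a gerbe over $\cS_m$, for sufficiently divisible $m$.
\end{Lem}

\begin{proof}
By the comparison theorems between the \'etale and the classical topology,
we may argue analytically. Let $P$ be a small polydisc in a chart, with
$\pi_1(P\setminus\Delta)=\Z^j$, and let $P_m$ be its Kummer cover. The
gerbe over $P\setminus\Delta$ corresponds to an extension
\[
1\to G\to\Pi\to\Z^j\to1
\]
with $G$ finite. Only finitely many groups $\Pi$ occur. Each is finitely
generated with finite commutator subgroup, so its center has finite index.
By the transfer, for sufficiently divisible $m$, the map $x\mapsto x^m$ is
a homomorphism from $\Pi$ to its center which kills $G$. Its image $\Pi^m$
maps isomorphically onto $m\Z^j$. Thus the gerbe is
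$[(P_m\setminus\Delta)/(\Pi/\Pi^m)]$, and $[P_m/(\Pi/\Pi^m)]$ extends it.
The subgroup $\Pi^m$ involves no choice, and is compatible with shrinking
$P$ and with smooth maps of charts. So these extensions glue.
\end{proof}

\subsection{Toroidal resolution of rational maps}

Alexeev and Engel use a criterion of the following kind in the proof of the
main theorem of \cite{AE}.

\begin{Lem}\label{criterion}
Let $(S,\Delta)$ be an snc pair and $\varphi$ a rational map from $S$ to a
proper algebraic space. Suppose that, after every sequence of blow-ups of
strata, $\varphi$ is regular outside the singular locus of the boundary.
Then $\varphi$ is a morphism after some such sequence.
\end{Lem}

\begin{proof}
The closure $G$ of the graph is dominated by the blow-up of an ideal $J$.
By Tevelev's theorem, in the form \cite[Theorem 4]{Kol19}, some sequence of
blow-ups of strata makes $J$ invertible at the generic point of every
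stratum. So we may assume that $\varphi$ is regular at these points. We show
that it is then regular everywhere.

Let $x$ lie in the open part $T^o$ of a stratum of codimension $j\ge2$.
Every point of $G_x$ is the limit of $\varphi$ along a curve through $x$
not contained in $\Delta$. Let $w\in\Z_{>0}^j$ be its orders of contact
with the branches of $\Delta$. Extract the monomial divisor $E_w$ by
blow-ups of strata. The curve lifts to a curve through the open part
$E_w^o$, which is a torus bundle over $T^o$.

By assumption, $\varphi$ is regular along $E_w^o$. It is constant on the
general fibers of $E_w^o\to T^o$, since it is regular at the generic point
of $T^o$. By continuity it is constant on every fiber. So the limit point
depends only on $w$. Hence $G_x$ is countable, thus finite, and $\varphi$
is regular at $x$.
\end{proof}

\end{document}
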